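\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\def\ZZ{{\mathbb Z}}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\TT{{\mathbb T}}
\def\DD{{\mathbb D}}
\def\EE{{\mathbb E}}
\def\A{{\mathcal A}}
\def\U{{\mathcal U}}
\def\ep{\varepsilon}
\def\dist{\operatorname{dist}}
\def\sech{\operatorname{sech}}

\title[Chaotic breathers]{Construction of chaotic breathers in disordered
lattices: Anderson localization with positive entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct solutions of the cubic nonlinear Schr\"odinger equation on a
disordered chain which are chaotic and exponentially localized, uniformly for
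all times.

The potential and the hopping are random and the disorder is strong. For almost
every realization we obtain a compact invariant set in $\ell^2(\ZZ)$, with a
common exponential bound, which has positive topological entropy. In particular,
a wave packet that never spreads need not be almost periodic, even
asymptotically.

The chaos takes place on four sites, and it forces infinitely many undamped modes
whose frequencies are dense. We use the freedom in the symbolic dynamics to keep
all these modes bounded. The main tool is a selection lemma, which finds a path in
a tree whose Fourier sums have a sublinear bound on every interval of time.
\end{abstract}

\tableofcontents

\section{Introduction}

The purpose of this paper is to show that Anderson localization is compatible
with chaos in a nonlinear lattice. We consider the equation
\begin{equation}\label{nls}
i\dot\psi_n=V_n\psi_n+J_{n-1}\psi_{n-1}+J_n\psi_{n+1}+|\psi_n|^2\psi_n,
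\qquad n\in\ZZ,
\end{equation}
where the potential $V_n$ and the hopping $J_n$ are independent random variables.

Without the cubic term, the orbits that stay in a compact subset of $\ell^2$ are
exactly the almost periodic ones. For nonlinear disordered chains, the solutions
known to be localized for all times are of the same kind. They are periodic
\cite{AF}, quasi-periodic \cite{BW,LW} or almost periodic \cite{FSW}, and they
are obtained by methods of KAM type. For general data there are bounds on the
speed of spreading, see \cite{WZ,CSZ,DGHH}.

Chaos, on the other hand, is regarded as the cause of spreading. This is the
basis of the theories proposed in \cite{FlKS,Basko} to explain the numerical
experiments \cite{PS,FlKS}. We refer to \cite{FKS} for a review. For large mass,
it is proved in \cite{KKFA} that a part of the wave packet does not spread, and it
is suggested there that its limit is quasi-periodic; see also \cite{JKA}. For
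Schr\"odinger equations in Euclidean space, the statement that localized solutions
are almost periodic is known as the \emph{petite conjecture} \cite{Soffer}.

This leads to the following question. \emph{If a solution of \eqref{nls} is
localized for all times, does it have to be almost periodic, at least
asymptotically? Can the flow have positive entropy on a compact set?}

We will show that the answer to the first question is no and the answer to the
second is yes (Theorem~\ref{thmrandom} and Corollary~\ref{corentropy}). For almost
every realization of the disorder, every sequence of two symbols is the itinerary
of a solution, and all these solutions satisfy the same exponential bound. We will
call them \emph{chaotic breathers}. As far as we know, no solution of a nonlinear
Anderson model was known to be both localized and chaotic for all times.

Horseshoes in finite chains are classical, see e.g.\ \cite{HGJCC}. Homoclinic
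phenomena have also been found in infinite lattices that contain finite
dimensional invariant subsystems \cite{GG}. In \eqref{nls} no finite set of sites
is invariant, and a chaotic region acts on every linear mode of the chain. These
modes are not damped, so that an arbitrarily small effect can accumulate.

Our method is to treat the symbolic dynamics as a control. A cluster of four
sites emits one pulse in each window of time, and we can choose the instant and
the shape of the pulse from a finite list. We represent the whole forcing of the
modes, including the nonlinear terms at all the other sites, by a function of the
frequency. Then we choose the pulses so that this function stays bounded at every
eigenvalue.

There are infinitely many constraints, each with its own time scale, and finitely
many options at each step. A random choice does not work, since it eventually
produces long coherent runs. Discarding these runs creates a bias, which is felt
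by the slower modes. Lemma~\ref{selection} removes the bias exactly at each scale
before passing to the next one. Its proof combines a martingale--coboundary
decomposition in the manner of \cite{Gordin} with a fixed point argument. The
filters of Section~\ref{secfilter} follow the idea of noise shaping in
sigma-delta quantization \cite{DD,Gunturk}.

We state the limitations of the result. We need strong disorder and large mass.
We also need that the hopping takes arbitrarily small values, although only three
weak bonds are used. The case of constant hopping and the case of small mass
remain open. The solutions are unstable and specially chosen, so that they do not
contradict the expectation that \emph{typical} chaotic wave packets spread.

\begin{remark}
It may be useful to see where the usual heuristic argument fails. A mode of
frequency $E_j$, forced by a signal with spectral density $\varrho$, gains mass at
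a rate proportional to $\varrho(E_j)$. The $E_j$ are dense in the spectrum. Hence,
a continuous density which does not vanish identically on the spectrum heats some
mode. In our construction, the signal is shaped so that it has a notch at each
$E_j$, and the widths of the notches are summable.
\end{remark}

\section{Basic setup and preliminaries}

We always assume that $|V_n|\le1$ and $0<J_n\le1/4$. Equation \eqref{nls}
generates a continuous flow $U_t$ on $\ell^2(\ZZ)$, which preserves the mass
$\sum|\psi_n|^2$ and the energy. We denote
\[
I=[-3/2,3/2],\qquad \DD=\{E\in\CC \mid |E|\le3\}.
\]

\subsection{Splitting of the chain}
We call $x=(\psi_1,\dots,\psi_4)$ the \emph{cluster}. It is attached to two
half-lines by the bonds $\delta_-=J_0$ and $\delta_+=J_4$. For $n\ge1$ we write
\[
\psi_{1-n}=b^-_n=\delta_-u^-_n,\qquad \psi_{4+n}=b^+_n=\delta_+u^+_n .
\]
Setting $o(x)=(o_-,o_+)=(x_1,x_4)$, we have
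\begin{equation}\label{bath}
i\dot u^\pm=H^\pm u^\pm+F^\pm,\qquad
F^\pm=o_\pm(x)\,\mathbf e_1+\delta_\pm^2|u^\pm|^2u^\pm .
\end{equation}
Here $H^\pm$ are Jacobi matrices on $\{1,2,\dots\}$ with spectrum in $I$, and
$\mathbf e_1$ is the first vector of the standard basis.

\subsection{The half-lines}\label{sechalf}
Let $H$ be one of $H^\pm$. In this subsection we denote its own coefficients by
$V_n,J_n$, $n\ge1$. We introduce
\[
W_n=\frac{5^{n-1}}{J_1\cdots J_{n-1}},\qquad \|u\|_X=\sum_{n\ge1}W_n|u_n| .
\]
The Banach space $X$ with this norm is an algebra, and $H$ acts on it with norm
at most $7$. Hence, solutions with finitely supported data stay in $X$.

Let $P(E)=(P_n(E))_{n\ge1}$ be the solution of $HP=EP$ with $P_1=1$. The three term
recursion gives $|P_n(E)|\le W_n$ on $\DD$. Given a solution of \eqref{bath} with
$u(0)=0$, we define its \emph{transform}
\[
M_t(E)=\int_0^te^{iEt'}\sum_nP_n(E)F_n(t')\,dt' .
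\]
The sum is holomorphic and bounded by $\|F(t')\|_X$ on $\DD$. If
$H\phi_j=E_j\phi_j$, then $\phi_j(n)=\phi_j(1)P_n(E_j)$, and Duhamel's formula gives
\begin{equation}\label{modes}
\langle\phi_j,u(t)\rangle=-i\phi_j(1)e^{-iE_jt}M_t(E_j).
\end{equation}
When we consider both half-lines, we regard $M_t=(M^-_t,M^+_t)$ as a function with
values in $\CC^2$.

\begin{defi}\label{defloc}
We say that $H$ is \emph{$K_0$-localized} if it has an orthonormal basis of real
eigenfunctions $(\phi_j)_{j\ge1}$ such that
\[
a_n:=\sum_j256^{\,j}\,|\phi_j(1)\phi_j(n)|\qquad\text{satisfies}\qquad
\sum_nW_na_n^3\le K_0 .
\]
\end{defi}

Since $W_n\ge 20^{n-1}$, the $a_n$ decay exponentially, with a bound that depends
only on $K_0$.

\subsection{Weighted norms for functions of the frequency}
Let $T$ be a positive integer. We call $[kT,(k+1)T)$ the \emph{window} $k$. For a
sequence $c=(c_s)_{s\in\ZZ}$ in $\CC^2$ we set
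\[
\hat c(E)=\sum_sc_se^{iEs},\qquad
\|c\|_k=\sum_sw(\lfloor s/T\rfloor-k)\,|c_s|_1,\qquad w(i)=e^{\sqrt{|i|}},
\]
where $|\cdot|_1$ is the $\ell^1$ norm of $\CC^2=\RR^4$. We note that
$\sum_i1/w(i)\le5$. We say that $c$ \emph{represents} $f:I\to\CC^2$ if $\hat c=f$ on
$I$. We denote by $\|f\|_k$ the minimum of $\|c\|_k$ among the representatives.

Let $\U_k$ be the set of functions $\zeta e^{iEs}$, where $s$ is an integer in the
window $k$ and $\pm\zeta$ is a vector of the standard basis of $\RR^4$.

\begin{lemma}\label{gevrey}
Let $G$ be holomorphic and bounded by $1$ on $\DD$, and let $t\in\RR$. Then
$e^{iEt}G(E)$ has a representative with $|c_s|_1\le Ce^{-|s-t|^{2/3}/C}$.
Consequently,
\[
\|e^{iEt}G\|_k\le C\,w(\lfloor t/T\rfloor-k).
\]
The constants are absolute.
\end{lemma}

\begin{proof}
Multiply by a cut-off of Gevrey class $3/2$, equal to $1$ on $I$ and supported in
$(-2,2)$, and take the Fourier coefficients on $[-\pi,\pi]$.
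\end{proof}

\section{Formulation of the results}

We will observe the cluster through the imbalance
\[
Z(x)=\big||x_1|^2-|x_2|^2\big|+\big||x_3|^2-|x_4|^2\big| .
\]

\begin{defi}
Fix $T$ and $\lambda>2$. A solution has \emph{symbol} $0$ in the window $k$ if the
maximum of $Z(x(t))$ is at least $\lambda$ on the first half of the window and at
most $1$ on the second half. It has symbol $1$ if the same holds with the halves
exchanged. The sequence of symbols is the \emph{itinerary}.
\end{defi}

We first state a deterministic result.

\begin{thm}\label{thmdet}
Let $v\in[-1,1]$ and $J\in(0,1/4]$. There exist $\lambda>2$ and $\beta_0>0$ such
that, for every $\beta\in(0,\beta_0)$, there is an integer $T$ with the following
property. For every $K_0$ there are $\delta_0,C>0$ such that, if
\begin{itemize}
\item[{\bf H1}] $H^-$ and $H^+$ are $K_0$-localized,
\item[{\bf H2}] $|V_n-v|\le\delta_0$ for $1\le n\le4$, and
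$|J_1-J|,\ |J_2-\beta|,\ |J_3-J|\le\delta_0$,
\item[{\bf H3}] $\delta_-,\delta_+\le\delta_0$,
\end{itemize}
then every sequence $(\alpha_k)_{k\ge0}$ in $\{0,1\}$ is the itinerary of a solution
of \eqref{nls} whose initial datum is supported in $\{1,2,3,4\}$ and which satisfies
\begin{equation}\label{envelope}
|x(t)|\le C,\qquad |u_n^\pm(t)|\le C\big(a_n^\pm+1/W_n^\pm\big),\qquad n\ge1,\quad t\ge0 .
\end{equation}
\end{thm}

We now come to the random chain. We assume that all the variables $V_n,J_n$ are
independent and that:
\begin{itemize}
\item[{\bf R1}] The $V_n$ have a common bounded density, supported in $[-1,1]$.
\item[{\bf R2}] $J_n=\ep\,\xi_n$, where the $\xi_n\in(0,1]$ are identically
distributed and $\EE|\log\xi_n|<\infty$.
\item[{\bf R3}] $0$ belongs to the support of the distribution of $\xi_n$.
\end{itemize}
For instance, all the variables can be uniformly distributed.

\begin{thm}\label{thmrandom}
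Assume {\bf R1}--{\bf R3} and let $\ep>0$ be small enough, depending on the two
distributions. Then there are $\lambda$ and $T$ such that, almost surely, there
exist $n_0\in\ZZ$ and $C>0$ with the following properties. Itineraries refer to
the cluster $\{n_0+1,\dots,n_0+4\}$.
\begin{itemize}
\item[A)] Every sequence in $\{0,1\}^\ZZ$ is the itinerary of a solution such that
\begin{equation}\label{expbound}
|\psi_n(t)|\le C\,\ep^{\,0.9\,|n-n_0|}\qquad\text{for all } n\in\ZZ,\ t\in\RR .
\end{equation}
\item[B)] Every one-sided sequence is the itinerary of a solution which is
supported on four sites at $t=0$ and satisfies \eqref{expbound} for $t\ge0$.
\end{itemize}
\end{thm}

\begin{cor}\label{corentropy}
Under the same assumptions, almost surely:
\begin{enumerate}
\item There is a compact invariant set $\A\subset\ell^2(\ZZ)$, consisting of
solutions that satisfy \eqref{expbound}, on which the flow has topological entropy
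at least $(\log2)/T$.
\item If the itinerary of a solution in {\rm B)} is not eventually periodic, the
solution is not asymptotic to an almost periodic function as $t\to+\infty$.
\item The set $\A$ carries an ergodic invariant probability measure of positive
entropy. For this measure and some $n$, the spectral measure of the stationary
process $\psi_n(t)$ has a non-zero absolutely continuous part.
\end{enumerate}
\end{cor}

\begin{remark}
Assumption {\bf R3} is only used to find {\bf H2}--{\bf H3} somewhere in the chain.
By Lemma~\ref{lemloc}, Theorem~\ref{thmdet} also applies to the usual Anderson
model at strong disorder, after adjusting four values of the potential and
weakening three bonds. The sign of the nonlinearity is irrelevant, since
$\psi_n\mapsto(-1)^n\overline{\psi_n}$ changes it together with the sign of $V$.
\end{remark}

The proof of Theorem~\ref{thmdet} has three independent ingredients: the selection
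lemma (Section~\ref{secselection}), the dynamics of the cluster
(Section~\ref{seccluster}) and a linear filter (Section~\ref{secfilter}). They are
combined in Section~\ref{secproof}.

\section{The selection lemma}\label{secselection}

We consider rooted trees in which each node $h$ has a finite, non-empty set of
children. We denote by $|h|$ the depth of $h$. Each child $h'$ of $h$ carries a
\emph{label} $f(h'):I\to\CC^2$. A \emph{law} at $h$ is a probability on its
children, and the \emph{mean} of a law is the expectation of the label.

\begin{lemma}[Selection lemma]\label{selection}
There is an absolute constant $\gamma_0>0$ with the following property. Let
$0<\rho\le K$. Assume that, for every node $h$,
\begin{enumerate}
\item $\|f(h')\|_{|h|}\le K$ for all the children $h'$ of $h$,
\item for every $g\in\U_{|h|}$ there is a law at $h$ whose mean $\bar f$ satisfies
$\|\bar f-\rho g\|_{|h|}\le\gamma_0\rho$.
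\end{enumerate}
Then there is an infinite path $h_0,h_1,\dots$ from the root such that
\begin{equation}\label{sublinear}
\sup_{E\in I}\Big|\sum_{k\in\Lambda}f(h_{k+1})(E)\Big|\le C_*|\Lambda|^{3/4}
\end{equation}
for every finite interval $\Lambda$ of non-negative integers. The constant $C_*$
depends only on $K,\rho,T$.
\end{lemma}

It is important that the labels may depend on the past in an arbitrary way, and
that \eqref{sublinear} does not depend on the position of $\Lambda$.

The proof is iterative. We say that a tree has \emph{parameters}
$(T,K,A,\theta,\gamma)$ if (1) holds, all the labels are bounded by $A$ on $I$,
and every node $h$ has
\begin{itemize}
\item a law $p^0$ whose mean has norm at most $\theta$,
\item for each $g\in\U_{|h|}$, a law $p^g$ whose mean is within $\gamma\rho$ of
$\rho g$.
\end{itemize}
Both conditions refer to $\|\cdot\|_{|h|}$. Averaging the laws for $g$ and $-g$,
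we see that the initial tree has parameters $(T,K,K,\gamma_0\rho,\gamma_0)$. We set
$C_0=2\sum_iw(i)^{-1/2}$, which is larger than $5$. During the iteration we will
keep
\begin{equation}\label{standing}
\gamma\le1/10,\qquad 2C_0\theta\le\rho\le A .
\end{equation}

\subsection{Removing the mean}

\begin{lemma}\label{coboundary}
Under \eqref{standing}, each node $h$ has a law $p_h$ and a sequence $\Gamma(h)$
such that $f(h')+\hat\Gamma(h')-\hat\Gamma(h)$ has expectation zero under $p_h$ and
\begin{equation}\label{gammabound}
\sum_sw(\lfloor s/T\rfloor-|h|)^{1/2}\,|\Gamma_s(h)|_1\le C_0\theta .
\end{equation}
\end{lemma}

\begin{proof}
Let $d$ be a sequence supported in the window $|h|$, with
$\|d\|:=\|d\|_{|h|}\le10\theta$. Taking the positive and negative parts of its real
coordinates, we write $\hat d=\sum_gd_g\,g$, with $d_g\ge0$ and $\sum d_g=\|d\|$.
Consider the law
\[
p(h,d)=\Big(1-\frac{\|d\|}\rho\Big)p^0+\sum_g\frac{d_g}\rho\,p^g .
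\]
Fix representatives for the errors in the means of $p^0$ and $p^g$. Then the mean
of $p(h,d)$ is represented by $d+r(h,d)$, where $r$ is continuous in $d$ and
\[
\|r(h,d)\|_{|h|}\le\theta+\gamma\|d\|\le2\theta .
\]

Given a choice of $d(h)$ for all the nodes, we write $p_h=p(h,d(h))$ and
$r(h)=r(h,d(h))$. We denote by $\EE_h$ the expectation over the paths $(h_m)$ that
pass through $h$ and follow these laws afterwards. We want to solve
\begin{equation}\label{fixed}
d(h)=-\mathbf 1_{\text{window }|h|}\ \EE_h\sum_{m\ge0}r(h_m)\qquad\text{for all }h .
\end{equation}
The right-hand side has norm at most $\sum_m2\theta/w(m-|h|)\le10\theta$. The series
converges uniformly, so it is continuous for the product topology. By the
Schauder--Tychonoff theorem, \eqref{fixed} has a solution.

For $|h|=k$ we define, coordinate by coordinate,
\[
\Gamma(h)=\EE_h\sum_{m\ge k}\big(d(h_m)+r(h_m)\big).
\]
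Then $\Gamma(h)=d(h)+r(h)+\EE_h\Gamma(h_{k+1})$, which is the first claim. On the
windows $i<k$ we have $\Gamma(h)=\EE_h\sum_{m\ge k}r(h_m)$. On the windows $i\ge k$,
equation \eqref{fixed} at the node $h_i$ gives $\Gamma(h)=-\sum_{m<k}r(h_m)$. In
both cases $|i-m|=|i-k|+|k-m|$, and hence
\[
w(i-k)^{1/2}\le w(i-m)\,w(m-k)^{-1/2}.
\]
Summing over $m$ we obtain \eqref{gammabound}.
\end{proof}

\subsection{The inductive step}
Let $N$ be a large integer. We construct a new tree, with windows of length
$T'=NT$. To a descendant $h'$ of $h$, $N$ generations later, we assign the label
\[
f'(h')=\sum_{\text{steps from $h$ to $h'$}}f+\hat\Gamma(h')-\hat\Gamma(h).
\]
Starting from the root, we retain $h'$ as a child of $h$ only if
\[
\sup_I|f'(h')|\le A':=N^{2/3}A .
\]

Consider the new norm attached to $h$. For the labels of the $N$ steps, it is
bounded by the old norm. For $N\ge4$ we have $w(1+|i|/N)\le e\,w(i)^{1/2}$. Hence,
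by \eqref{gammabound}, the new norm of $\Gamma$ at any of the $N+1$ nodes involved is
at most $eC_0\theta$. Therefore, the new labels have norm at most
$K'=NK+2eC_0\theta$.

Suppose first that we follow the laws $p_h$ for $N$ steps. Then $f'(E)$ is a sum of
$N$ martingale differences, each bounded by $2A$, and the mean of $f'$ is zero.

Suppose now that $g$ is one of the unit functions for the new window. It belongs to
$\U_k$ for one of the $N$ old windows. We use $p^g$ at this step and $p_h$ at all the
others. Then $f'(E)$ is a sum of martingale differences bounded by $4A$, plus one
conditional mean bounded by $2A$. The mean of $f'$ is within
$\gamma\rho+2eC_0\theta$ of $\rho g$.

The function $|f'|$ has Lipschitz constant at most $CK'T'$ on $I$. Applying Azuma's
inequality on a grid of $CK'T'/\rho$ points, we find that in both cases the
probability of not being retained is at most
\[
P=C\,(K'T'/\rho)\,e^{-N^{1/3}/C}.
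\]
If $P<1$, we can condition on being retained. This changes the mean by at most
$2K'P$. Thus, the new tree has parameters $(T',K',A',\theta',\gamma')$ with
\begin{equation}\label{newparameters}
\theta'=2K'P,\qquad \gamma'=\gamma+(2eC_0\theta+\theta')/\rho .
\end{equation}

\subsection{Iteration and proof of Lemma~\ref{selection}}
At the step $\ell\ge0$ we take $N=N_\ell=2^\ell N_0$. We denote
$L_\ell=N_0\cdots N_{\ell-1}$, so that $T_\ell=TL_\ell$,
$K_\ell\le2^\ell KL_\ell$ and $A_\ell=KL_\ell^{2/3}$. The factor
$\exp(-N_\ell^{1/3}/C)$ dominates all these quantities. Hence, if $N_0$ is large
depending on $K,\rho,T$, all the probabilities $P$ are smaller than $1$ and
\[
\sum_{\ell\ge1}\theta_\ell\le\theta_0=\gamma_0\rho .
\]
By \eqref{newparameters}, $\gamma_\ell\le(2+4eC_0)\gamma_0$. We fix $\gamma_0$ so
that \eqref{standing} holds for all $\ell$.

The infinite paths of the successive trees form a decreasing sequence of non-empty
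compact sets of paths of the initial tree. We take a path in the intersection.

On a block $[mL_\ell,(m+1)L_\ell)$, the sum of the initial labels differs from the
label of level $\ell$ only by the values of the $\hat\Gamma$ at the two ends. These
add up to at most $2C_0\sum\theta_i\le2K$. So, the sum is bounded by
$3KL_\ell^{2/3}$. If $L_\ell\le|\Lambda|<L_{\ell+1}$, then $\Lambda$ is a disjoint
union of blocks of levels $i\le\ell$, with at most $2N_i$ blocks of level $i$.
Therefore, the sum over $\Lambda$ is bounded by $CKN_\ell L_\ell^{2/3}$. Since
$N_\ell\le C(N_0)L_\ell^{1/12}$, we obtain \eqref{sublinear}. \qed

\section{Dynamics of the cluster}\label{seccluster}

By the \emph{isolated cluster} we mean the system on $\CC^4$ with potential $v$,
bonds $J,\beta,J$ and $\delta_\pm=0$. For $\beta=0$ it consists of two dimers.

\subsection{Homoclinic orbits}
The dimer is integrable \cite{ELS,KC}. For $m>J$ it has the solution
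$y_1=y_2=\sqrt m\,e^{-i\omega t}$, with $\omega=v+J+m$, which we call the \emph{rest
state}. Modulo the phase, it is a saddle with exponents $\pm\lambda$, where
$\lambda=2\sqrt{J(m-J)}$. One checks by substitution that it has the homoclinic orbit
\begin{equation}\label{pulse}
y_{1,2}(t)=\frac{e^{-i\omega t}}{2\sqrt J}\,
\big(2J-i\lambda\tanh\lambda t\pm\lambda\sech\lambda t\big),
\qquad |y_{1,2}|^2=m\pm\lambda\sech\lambda t .
\end{equation}
Integrating by parts and discarding the oscillating boundary terms, we have
\begin{equation}\label{fourier}
\int_\RR y_{1,2}(t)e^{iEt}\,dt=\frac{\pi}{\sqrt J}\,\frac{e^{\pm\nu}}{\sinh2\nu},
\qquad \nu=\frac{\pi(E-\omega)}{2\lambda}.
\end{equation}
What we need from \eqref{fourier} is that it never vanishes.

Let $\tau_0\le1/100$ be a small absolute constant, which will be fixed in
Lemma~\ref{authority}. We choose the rest states of the left and right dimers so
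that their frequencies are
\[
\omega_-=\frac{2\pi}{\tau_0}\Big(q+\frac14\Big),\qquad
\omega_+=\omega_-+\frac{2\pi}{\tau_0},
\]
with $q$ a large integer. We denote their masses per site by $m_\pm$ and their
exponents by $\lambda_-<\lambda_+$. From now on $\lambda=\lambda_-$. We take $q$ so
large that
\begin{equation}\label{lambdalarge}
\lambda\ge\max(100,\,40C_1),
\end{equation}
where $C_1$ is the absolute constant in Lemma~\ref{authority}.

Let $\Sigma\subset\CC^4$ be the level set of the mass and the energy of the isolated
cluster, for the values that they take when $\beta=0$ and both dimers are at rest.

\begin{lemma}\label{melnikov}
For $\beta>0$ small, the isolated cluster has solutions $x^0,x^-,x^+$ in $\Sigma$
such that:
\begin{enumerate}
\item $x^0(t+\tau)=e^{-i\omega\tau}x^0(t)$, where
$(\omega,\tau)\to(\omega_-,\tau_0)$ as $\beta\to0$. The torus
$\TT=\{e^{i\chi}x^0(t)\}$ projects to a hyperbolic periodic orbit in $\Sigma/U(1)$,
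with exponents close to $\pm\lambda_-$ and $\pm\lambda_+$.
\item The $x^\sigma$, $\sigma=\pm$, project to transverse homoclinic orbits.
Uniformly in $\beta$, we have $\dist(x^\sigma(t),\TT)\le Ce^{-\lambda|t|/2}$, and
$|x^\sigma(t)-x^0(t)|\le Ce^{\lambda t/2}$ for $t\le0$.
\item As $\beta\to0$, $x^\sigma$ converges locally uniformly to a solution in which
the dimer $\sigma$ follows \eqref{pulse}, up to a phase and a translation of time
smaller than $\tau_0$, and the other one is at rest.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\beta=0$. Since $\omega_-\ne\omega_+$, the mass and the energy are independent
along the orbits that we consider, and they determine $(m_-,m_+)$ among the nearby
rest states. Hence $\Sigma/U(1)$ is a manifold of dimension five, and the rest states
give a hyperbolic orbit of period $\tau_0$. This orbit persists, which proves (1).

For $\beta=0$, its invariant manifolds have dimension three. They intersect along
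the surface of orbits in which the left dimer follows \eqref{pulse} and
$x_3=x_4=\sqrt{m_+}\,e^{-i\omega_+t-i\chi}$. They are transverse in the hyperbolic
directions of the right dimer, so that the sum of their tangent spaces is the kernel
of the differential of the first integral $|x_3|^2+|x_4|^2$. For $\beta>0$, the time
derivative of this function is $2\beta\operatorname{Im}(\overline{x_3}\,x_2)$.
Therefore, the splitting is measured to first order by the Melnikov function
\cite{HM,Robinson}
\[
\chi\mapsto2\sqrt{m_+}\,\operatorname{Im}
\Big(e^{i\chi}\int_\RR y_2(t)e^{i\omega_+t}\,dt\Big).
\]
The boundary terms discarded in \eqref{fourier} are those accounted for by the
displacement of the periodic orbit. By \eqref{fourier}, this function has simple
zeros. The implicit function theorem gives a transverse homoclinic orbit $x^-$, and
exchanging the dimers we get $x^+$. We adjust their phase and origin of time so that
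they are asymptotic to $x^0$ in the past. The remaining claims follow from the
continuous dependence of the local invariant manifolds on $\beta$.
\end{proof}

\subsection{The transform of a pulse}
The frequencies $\omega_p=\omega+2\pi p/\tau$, $p\in\ZZ$, of
$x^0(t)=\sum_px_{(p)}e^{-i\omega_pt}$ lie outside $\DD$. So, we can define on $\TT$
\[
\Theta(e^{i\chi}x^0(t);E)=e^{i\chi}\sum_p\frac{o(x_{(p)})\,e^{-i\omega_pt}}{i(E-\omega_p)} .
\]
Along the orbits in $\TT$ we have $\frac d{dt}(e^{iEt}\Theta)=e^{iEt}o(x)$. We extend
$\Theta$ to a smooth $U(1)$-equivariant function of $x\in\CC^4$, holomorphic in $E$,
by means of a retraction and a cut-off. Then we set
\[
\Phi^\sigma(E)=\int_\RR\Big[e^{iEt}o(x^\sigma(t))
-\frac d{dt}\big(e^{iEt}\Theta(x^\sigma(t);E)\big)\Big]dt\ \in\CC^2 .
\]
The integrand is $e^{iEt}$ times a function of size $O(e^{-\lambda|t|/2})$. As
$\beta\to0$, the matrix $\Phi=(\Phi^-,\Phi^+)$ converges uniformly near $\DD$ to a
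diagonal matrix. Its diagonal entries are given by \eqref{fourier}, up to
non-vanishing factors. Hence, for $\beta$ small, $\Phi$ is invertible in a
neighborhood of $\DD$. Since $\omega_-\tau_0\equiv\pi/2$ modulo $2\pi$, we can also
assume that
\begin{equation}\label{zsmall}
z(E):=e^{i(E-\omega)\tau}\quad\text{satisfies}\quad |z(E)+i|\le4\tau_0\quad\text{on }\DD .
\end{equation}
We fix such a $\beta$. In the rest of this section, constants $C$ may depend on the
isolated cluster but not on $T$.

Suppose that we are given a window $k$, a symbol $\alpha\in\{0,1\}$ and a point of
$\TT$. We write the point as $e^{i\chi}x^0(kT-t_0)$, with
$t_0\in kT+(1+2\alpha)T/5+[0,\tau)$. Let $D=\lfloor T/(5\tau)\rfloor-1$. We define the
\emph{model orbits}
\[
\bar x_{\sigma,l}(t)=e^{i\chi}e^{-i\omega l\tau}x^\sigma(t-t_0-l\tau),
\qquad \sigma=\pm,\quad 0\le l\le D .
\]
At time $kT$ they are within $Ce^{-\lambda T/10}$ of the given point, and at time
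$(k+1)T$ they are equally close to $\TT$. Their pulse takes place in the half of the
window prescribed by $\alpha$. Replacing $x^\sigma$ by $\bar x_{\sigma,l}$ in the
integral that defines $\Phi^\sigma$, we obtain
\[
\bar f_{\sigma,l}(E)=e^{i\chi}e^{iEt_0}z(E)^l\,\Phi^\sigma(E).
\]

The pulses occupy only a fifth of the window. The next lemma shows that their convex
combinations nevertheless reproduce a small source at any instant of it.

\begin{lemma}\label{authority}
There are absolute constants $\tau_0$ and $C_1$ such that, for $T$ large, there is
$\rho\ge e^{-C_1T}/C$ with the following property. For any $k$, $\alpha$, any point of
$\TT$ and any $g\in\U_k$, there is a probability $(p_{\sigma,l})$ such that
\[
\Big\|\sum p_{\sigma,l}\,\bar f_{\sigma,l}-\rho g\Big\|_k\le\gamma_0\rho/2 .
\]
\end{lemma}

\begin{proof}
Write $g=\zeta e^{iEs}$. Let $Q$ be a matrix polynomial, independent of $T$, such that
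$\Phi Q$ is within $\gamma'$ of the identity on $\DD$. Here $\gamma'$ is a small
absolute constant. Let $G_\sigma$ be the components of
$e^{-i\chi}e^{iE(s-t_0)}Q(E)\zeta$.

We regard $G_\sigma$ as a holomorphic function of $z$ in the disc $|z+i|\le1/2$. Since
$|s-t_0|\le T$, it is bounded there by $Ce^{T/\tau}\le Ce^{5D}$. We extend it to
$|z-i|\le1/2$ by $G_\sigma(\bar z)=\overline{G_\sigma(z)}$. Let
$\kappa=\lfloor(D-1)/2\rfloor$ and consider the Hermite interpolant
\[
R_\sigma(z)=\frac1{2\pi i}\oint G_\sigma(\eta)\,
\frac{(1+\eta^2)^\kappa-(1+z^2)^\kappa}{(\eta-z)(1+\eta^2)^\kappa}\,d\eta ,
\]
where the integral is over the boundaries of the two discs. On them
$|1+\eta^2|\ge3/4$.

The polynomial $R_\sigma$ is real and has degree less than $2\kappa$. Estimating it on
$|z|=2$, we see that its coefficients are bounded by $C_2B^D$, where $B$ is absolute
and $C_2$ does not depend on $T$. For $|z+i|\le4\tau_0$ we have
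$|1+z^2|\le9\tau_0$, and Cauchy's formula gives
\[
|G_\sigma-R_\sigma|\le Ce^{5D}(12\tau_0)^\kappa .
\]

All the coefficients of $(1+z)(1+z^2)^\kappa$ up to degree $2\kappa+1\le D$ are at
least $1$, and their sum is $2^{\kappa+1}$. We define $\rho$ by
$1/(2\rho)=2^{\kappa+2}C_2B^D$. There is $t_\sigma\in[C_2B^D,3C_2B^D]$ such that the
coefficients of
\[
\tilde R_\sigma=R_\sigma+t_\sigma(1+z)(1+z^2)^\kappa
\]
add up to $1/(2\rho)$. They are non-negative, and we let $p_{\sigma,l}$ be the
coefficients of $\rho\tilde R_\sigma$.

We now fix $\tau_0$ so small that, by \eqref{zsmall},
$|G_\sigma-\tilde R_\sigma|\le Ce^{-D}\le Ce^{-10T}$ for $E\in\DD$. Since
$|e^{iE(t_0-s)}|\le e^{3T}$ on $\DD$, we obtain
\[
\sum p_{\sigma,l}\bar f_{\sigma,l}=\rho\,e^{iEs}\big(\zeta+O(\gamma')+O(Ce^{-7T})\big)
\quad\text{on }\DD .
\]
The estimate follows from Lemma~\ref{gevrey}. Finally,
$\rho\ge(2B)^{-D}/C\ge e^{-C_1T}/C$.
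\end{proof}

\subsection{Shadowing in the infinite chain}
We now assume {\bf H2}--{\bf H3}, and we regard \eqref{nls} as a smooth flow on
$\CC^4\times X^-\times X^+$ with coordinates $(x,b^-,b^+)$.

The set $\mathcal K=\TT\cup\{e^{i\chi}x^\sigma(t)\}$ is compact and invariant for the
isolated cluster, and it projects to a hyperbolic set in $\Sigma/U(1)$. The remaining
directions are neutral: one is the phase, and two are measured by the mass and the
energy. Hence, over $\mathcal K$ there is a continuous invariant splitting
$\CC^4=\mathcal E^u\oplus\mathcal E^{cs}$, with $\dim_\RR\mathcal E^u=2$. Up to
constants, vectors grow at least like $e^{\lambda t/2}$ in $\mathcal E^u$ and at most
like $e^t$ in $\mathcal E^{cs}$.

Where $\sup|b^\pm_n|\le1$, the linearized equation of the chain is within
$O(\delta_0)$ of the direct sum of that of the isolated cluster and an operator of
norm at most $10$. By \eqref{lambdalarge}, $\mathcal E^u$ dominates all the other
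directions. We can therefore use the standard cone construction \cite{HPS}. There is a
neighborhood $\mathcal N$ of $\mathcal K$ such that, for $\delta_0$ small, a narrow
cone field around $\mathcal E^u$ is invariant after a fixed time along orbits in
\[
\tilde{\mathcal N}=\{x\in\mathcal N,\ \sup|b^\pm_n|<1\},
\]
and its vectors grow at least like $e^{\lambda t/3}/C$.

Let $\mathcal D_0\subset\Sigma\times\{b=0\}$ be the local strong unstable manifold of
$x^0(0)$ for the isolated cluster. An \emph{unstable disc at time $t$} is the image
under $U_t$ of a piece of $\mathcal D_0$ such that:
\begin{itemize}
\item the orbits of this piece stay in $\tilde{\mathcal N}$ during $[0,t]$,
\item the image is a graph, tangent to the cones, over a ball in $\mathcal E^u$ of a
fixed small radius.
\end{itemize}
We set $\vartheta=e^{-\lambda T/20}$. A solution is \emph{ready at time $kT$} if
$\psi(kT)$ is the center of an unstable disc at time $kT$ and
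$\dist(x(kT),\TT)\le\vartheta$. The solution with initial datum $(x^0(0),0,0)$ is ready
at time $0$.

\begin{lemma}\label{shadow}
Let $T$ be large and let $\delta_0$ be small depending on $T$. Assume that $\psi$ is
ready at time $kT$ and that $\|b^\pm(kT)\|_{\ell^2}\le\delta_0^{1/2}$. Let $\bar x$ be a
model orbit for the window $k$ and for a point of $\TT$ closest to $x(kT)$. Then there
is a solution $\psi'$, ready at time $(k+1)T$, such that
\begin{align}
|x'(t)-\bar x(t)|&\le C\vartheta, && kT\le t\le(k+1)T,\label{close}\\
|x'(t)-x(t)|+\|u'^\pm(t)-u^\pm(t)\|_X&\le C\vartheta\,e^{-(kT-t)}, && 0\le t\le kT.
\label{past}
\end{align}
\end{lemma}

\begin{proof}
Consider two orbits through the unstable disc, at distance $r$ at time $kT$. By the
expansion in the cones, their cluster components are at distance at most
$Cre^{-\lambda(kT-t)/3}$ at time $t\le kT$. Both have $u^\pm(0)=0$, and $\lambda/3>10$.
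Applying Gronwall's inequality to \eqref{bath} in $X$, we get the same bound for the
components $u^\pm$. In particular, $\|b^\pm\|_{\ell^2}\le2\delta_0^{1/2}$ on the whole
disc.

By the conservation of the total mass and energy, the cluster components of the disc
are within $o(1)$ of $\Sigma$. Here $o(1)$ refers to $\delta_0\to0$ with $T$ fixed. We
project them to $\Sigma$ with a smooth retraction. The result is a two dimensional
disc, nearly tangent to $\mathcal E^u$, whose center is within $C\vartheta$ of
$\bar x(kT)$.

The local strong stable manifolds of the points $e^{i\chi'}\bar x(kT+t')$, with
$\chi',t'$ small, form a submanifold of $\Sigma$ of codimension two. It has a uniform
size and it is uniformly transverse to $\mathcal E^u$. So, it meets the projected disc
at a point within $C\vartheta$ of $\bar x(kT)$. Let $\psi'(kT)$ be the corresponding
point of the unstable disc. Then \eqref{past} follows from the first paragraph.

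For the isolated cluster, the orbit of the intersection point converges exponentially
to some $e^{i\chi'}\bar x(\cdot+t')$, with $|\chi'|+|t'|\le C\vartheta$. Hence, it stays
within $C\vartheta$ of $\bar x$, and it ends the window within $Ce^{-\lambda T/10}$ of
$\TT$. During the window, $\|b'^\pm\|_{\ell^2}=o(1)$ and $x'$ differs from this orbit by
$o(1)$. This gives \eqref{close} and $\dist(x'((k+1)T),\TT)\le\vartheta$.

The orbit of $\psi'$ stays well inside $\tilde{\mathcal N}$ during the window.
Therefore, a small neighborhood of $\psi'(kT)$ in the disc is stretched onto an
unstable disc centered at $\psi'((k+1)T)$.
\end{proof}

\section{Removing the resonant frequencies}\label{secfilter}

Let $E_1,E_2,\dots\in I$ and $0<\eta_0\le1$. We set $\eta_j=256^{-j}\eta_0$ and
$z_j=e^{-iE_j}$. Denoting the delay by $(\mathsf Dc)_s=c_{s-1}$, we define the causal
convolution operators
\[
S_j=\frac{1-z_j\mathsf D}{1-(1-\eta_j)z_j\mathsf D}
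=1-\frac{\eta_jz_j\mathsf D}{1-(1-\eta_j)z_j\mathsf D},
\qquad S=\prod_{j\ge1}S_j .
\]
The kernel of $S_j$ has $\ell^1$ norm $2$, and the kernel of $S_j-1$ is bounded by
$\eta_j$. Therefore, the identity
\begin{equation}\label{telescope}
S-1=\sum_j\Big(\prod_{i<j}S_i\Big)(S_j-1)
\end{equation}
shows that the kernels of the partial products converge uniformly. We will apply $S$
and $S^{-1}$ only to sequences that decay like $e^{-|s|^{2/3}/C}$ as $s\to-\infty$. All
the manipulations are then justified by absolute convergence.

\begin{lemma}\label{filter}
The kernel of $S^{-1}-1$ at lag $d$ is bounded by $C\eta_0\,e^{C\log^2(2+d)}$.
Moreover, assume that
\begin{equation}\label{incoherent}
\Big|\sum_{s\in\Lambda}c_se^{iEs}\Big|\le B|\Lambda|^{3/4}
\qquad\text{for all $E\in I$ and all finite intervals }\Lambda .
\end{equation}
Then, for all $j$ and $t$,
\[
\sup_s|((S-1)c)_s|\le B\eta_0^{1/4},\qquad
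\Big|\sum_{s\le t}(Sc)_se^{iE_js}\Big|\le\frac{2B}{\eta_j}.
\]
\end{lemma}

\begin{proof}
We have $S_j^{-1}=1+\eta_jz_j\mathsf D/(1-z_j\mathsf D)$. So, the kernel of $S^{-1}-1$ is
majorized by the Taylor coefficients of $\prod_j(1+\eta_jy/(1-y))-1$. Evaluating at
$y=d/(d+1)$, we get the bound $e\,(\prod_j(1+\eta_jd)-1)$, which gives the first claim.

Summing by parts and using \eqref{incoherent} with $E=E_j$, we have
\[
|(S_j-1)c|\le\eta_j^2\sum_{d\ge1}(1-\eta_j)^{d-1}Bd^{3/4}\le B\eta_j^{1/4}.
\]
By \eqref{telescope}, $|(S-1)c|\le B\sum_j2^{j-1}\eta_j^{1/4}\le B\eta_0^{1/4}$. The same
bound holds if some factors of $S$ are omitted. Finally, the last sum in the statement
is $e^{iE_jt}$ times the value at $t$ of
\[
(1-z_j\mathsf D)^{-1}Sc=\big(1-(1-\eta_j)z_j\mathsf D\big)^{-1}\prod_{i\ne j}S_i\,c ,
\]
which is bounded by $\eta_j^{-1}(B+B\eta_0^{1/4})$.
\end{proof}

On sequences with values in $\CC^2$, we let $S$ act on each component with the
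eigenvalues of the corresponding $H^\pm$.

\section{Proof of Theorem~\ref{thmdet}}\label{secproof}

We fix the itinerary $(\alpha_k)$. We will construct a tree whose nodes are solutions
and apply Lemma~\ref{selection} to it. The constants are chosen in the order
\[
\text{cluster},\quad T,\ \rho,\quad K,\quad C_*,\ B,\quad \eta_0,\quad B',\quad\delta_0 .
\]
We denote by $C_T$ constants that depend only on the cluster and on $T$.

\subsection{The increments of the transform}
To a solution $\psi^h$, ready at time $kT$, we associate
\[
\mathfrak m^h(E)=M^h_{kT}(E)-e^{iEkT}\,\Theta(x^h(kT);E).
\]
The inductive hypothesis on the modes is that, on both half-lines,
\begin{equation}\label{inductive}
|M^h_{kT}(E_j)|\le B'\,256^{\,j}\qquad\text{for all }j .
\end{equation}
By \eqref{modes}, it implies that the linear evolution
$u^{\rm lin}(t)=e^{-iH(t-kT)}u^h(kT)$ satisfies $|u^{\rm lin}_n(t)|\le B'a_n$ for all $t$.
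In particular, $\|b^\pm(kT)\|_{\ell^2}\le\delta_0^{1/2}$ if $\delta_0$ is small depending on
$B'$ and $K_0$. We can then apply Lemma~\ref{shadow} to each of the model orbits
$\bar x_{\sigma,l}$ with symbol $\alpha_k$. The resulting solutions $\psi^{h'}$ are the
\emph{children} of $\psi^h$.

\begin{lemma}\label{increment}
Assume \eqref{inductive}, and let $\delta_0$ be small depending on $T,B',K_0$. Then the
child that corresponds to $(\sigma,l)$ satisfies
\begin{equation}\label{childbound}
|u^{h'}_n(t)|\le B'a_n+C_T/W_n,\qquad kT\le t\le(k+1)T .
\end{equation}
The increment $\mathfrak m^{h'}-\mathfrak m^h$ has a representative $f(h')$ with
$|f_s(h')|_1\le C_Te^{-|s-kT|^{2/3}/C}$, and
\[
\|\hat f(h')-\bar f_{\sigma,l}\|_k\le CT\vartheta ,
\]
where $C$ does not depend on $T$.
\end{lemma}

\begin{proof}
On the window we write $u^{h'}=u^{\rm lin}+\Xi$. By \eqref{past}, $\|\Xi(kT)\|_X\le1$.
By Definition~\ref{defloc},
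\[
\big\||u^{h'}|^2u^{h'}\big\|_X\le4\big(B'^3K_0+\|\Xi\|_X^3\big).
\]
Hence, for $\delta_0$ small, Gronwall's inequality applied to \eqref{bath} gives
$\|\Xi\|_X\le C_T$ on the window. This proves \eqref{childbound}. It also shows that the
nonlinear part of $F^{h'}$ has norm at most $\vartheta$ in $X$ during the window.

We split $\mathfrak m^{h'}-\mathfrak m^h$ in three terms.
\begin{itemize}
\item The integral over $[0,kT]$, which involves $F^{h'}-F^h$. Since $|b_n|\le1$ for both
solutions, \eqref{past} gives $\|F^{h'}(t)-F^h(t)\|_X\le C\vartheta e^{-(kT-t)}$.
\item The integral over the window of the nonlinear part of $F^{h'}$, which we have just
estimated.
\item The integral over the window of $e^{iEt}o(x^{h'})$, together with the two terms that
contain $\Theta$. By \eqref{close} and \eqref{past}, we can replace $x^{h'}$ and $x^h$ by
$\bar x_{\sigma,l}$, with an error $C\vartheta$ in the integrand and in the boundary terms.
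The result is the integral that defines $\bar f_{\sigma,l}$, restricted to the window. The
integrand that is omitted is bounded by $C\vartheta e^{-d}$ at distance $d$ from the window.
\end{itemize}
All the integrands and boundary terms have the form $e^{iEt}G(E)$, with $G$ holomorphic on
$\DD$. The two remaining claims follow from Lemma~\ref{gevrey}.
\end{proof}

By \eqref{lambdalarge} and Lemma~\ref{authority}, we can fix $T$ so large that
\begin{equation}\label{choiceT}
CT\vartheta\le\gamma_0\rho/4 .
\end{equation}

\subsection{The labels}
Given a node $h$ of depth $k$, with ancestors $h_0,\dots,h_k=h$, we set
$y^h=\sum_{i<k}f(h_{i+1})$. We define $c^h=S^{-1}y^h$ for $s<kT$ and $c^h=y^h$ for
$s\ge kT$. Since $S$ is causal, this means that
\begin{equation}\label{defc}
c^h+\mathbf 1_{s<kT}\,(S-1)c^h=y^h .
\end{equation}
For a child $h'$ of $h$ we set $q(h')=c^{h'}-c^h$. \emph{The label of $h'$ is the function
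$\hat q(h')$ on $I$.} Subtracting the equations \eqref{defc} for $h'$ and $h$, we obtain
\begin{equation}\label{formulaq}
q(h')=\tilde f+\mathbf 1_{s<(k+1)T}\,(S^{-1}-1)\tilde f,\qquad
\tilde f=f(h')-\mathbf 1_{\text{window }k}\,(S-1)c^h .
\end{equation}

Lemma~\ref{increment} gives a bound for $\|f(h')\|_k$ which depends only on the cluster and
$T$. Let $K$ be this bound plus $1+\rho$, and let $C_*=C_*(K,\rho,T)$ be the constant in
Lemma~\ref{selection}.

We say that the root is \emph{regular}. We say that a child $h$ of a regular node is
\emph{regular} if the labels $\hat q(h_1),\dots,\hat q(h)$ of its ancestral line satisfy
\eqref{sublinear} for all the intervals $\Lambda\subset[0,|h|)$.

\begin{lemma}\label{regular}
The constants $\eta_0,B',\delta_0$ can be chosen, in this order, so that every regular node
$h$, of depth $k$, satisfies \eqref{inductive}, and its children satisfy
\[
\|q(h')\|_k\le K,\qquad \|\hat q(h')-\bar f_{\sigma,l}\|_k\le\gamma_0\rho/2 .
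\]
\end{lemma}

\begin{proof}
We proceed by induction on $k$. We have $c^h=\sum_{i<k}q(h_{i+1})$, with
$\|q(h_{i+1})\|_i\le K$. Given an interval $\Lambda$ of integers, we compare
$\sum_{s\in\Lambda}c^h_se^{iEs}$ with the sum of the $\hat q(h_{i+1})(E)$ over the windows
$i<k$ contained in $\Lambda$. A window at distance $d$ windows from the closest end of
$\Lambda$ contributes at most $K/w(d)$ to the difference. So, the difference is at most
$10K$. Since $h$ is regular, $c^h$ satisfies \eqref{incoherent} with $B=C_*+10K$.

On $I$ we have $\mathfrak m^h=\mathfrak m^{h_0}+\hat y^h$. By \eqref{defc}, $y^h=Sc^h$ for
$s<kT$, and by Lemma~\ref{increment}, $\sum_{s\ge kT}|y^h_s|_1\le C_T$. Hence,
Lemma~\ref{filter} gives
\[
|M^h_{kT}(E_j)|\le2B/\eta_j+C_T .
\]
This is \eqref{inductive} with $B'=2B/\eta_0+C_T$. Therefore the children are defined and
Lemma~\ref{increment} applies to them.

Using Lemma~\ref{filter} in \eqref{formulaq}, together with the decay of $f(h')$, we get
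\[
\|q(h')-f(h')\|_k\le C_T\big(B\eta_0^{1/4}+\eta_0\big),
\]
provided that $B\eta_0^{1/4}\le1$. We note that $B$ does not depend on $\eta_0$. We choose
$\eta_0$ so that the right-hand side is at most $\min(1,\gamma_0\rho/4)$. This fixes $B'$, and
then we choose $\delta_0$. The two estimates follow from Lemma~\ref{increment} and
\eqref{choiceT}.
\end{proof}

\subsection{Passage to the limit}
We have defined children only for the regular nodes. We complete the tree in an artificial
way: a node $h$ which is not regular receives one child with label $\rho g$ for each
$g\in\U_{|h|}$. None of these artificial nodes is regular. By Lemmas~\ref{authority} and
\ref{regular}, the resulting tree satisfies the hypotheses of Lemma~\ref{selection}.

Let $(h_k)$ be the path given by that lemma. If $h_k$ is regular, then $h_{k+1}$ is one of its
true children, and it is regular by \eqref{sublinear}. Hence, the path never enters the
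artificial part of the tree.

By \eqref{past}, the solutions $\psi^{h_k}$ converge, uniformly on bounded intervals of time,
to a solution $\psi$ with initial datum in $\mathcal D_0$. On the window $k$, $\psi$ differs
from $\psi^{h_{k+1}}$ by at most $C\vartheta$, measured as in \eqref{past}. Therefore,
\eqref{childbound} gives \eqref{envelope}.

By \eqref{close}, on each window $x$ is within $C\vartheta$ of a model orbit with symbol
$\alpha_k$. For $\beta$ small, $Z$ is close to $0$ on $\TT$. By \eqref{pulse}, it reaches a
value close to $2\lambda_\sigma$ during a pulse, and the pulse is at a distance about $T/10$ or
more from the other half of the window. Hence, for $T$ large, the symbol of $\psi$ in the window
$k$ is $\alpha_k$. \qed

\section{Proof of Theorem~\ref{thmrandom} and Corollary~\ref{corentropy}}

\subsection{Finding the cluster in the random chain}
We choose $v$ in the support of $V_n$ and $J>0$ in the support of $J_n$. By {\bf R2}--{\bf R3},
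we can choose $\beta\in(0,\beta_0)$ in the support of $J_n$.

By Lemma~\ref{lemloc} there is $K_0$ such that, with positive probability, both $H^\pm$ are
$K_0$-localized and satisfy $a^\pm_n\le K_0\,\ep^{0.9n}$. Let $\delta_0$ be given by
Theorem~\ref{thmdet}. The event {\bf H2}--{\bf H3} has positive probability, and it is
independent of $H^\pm$. By the ergodic theorem, almost surely all these conditions hold for some
translate of the chain. Since $1/W_n\le\ep^{n-1}$, Theorem~\ref{thmdet} gives part B).

Given $\alpha\in\{0,1\}^\ZZ$, we apply B) to $(\alpha_{k-N})_{k\ge0}$ and we translate the time by
$NT$. The bound \eqref{expbound} defines a compact subset of $\ell^2$, and having a given symbol
in a given window is a closed condition. Passing to the limit along a subsequence
$N\to\infty$, we obtain part A). \qed

\subsection{Entropy and time spectrum}
Let $\A_0$ be the set of initial data of the solutions that satisfy \eqref{expbound} for all times
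and have a symbol in every window. It is compact and invariant under $U_T$. The two symbols define
disjoint closed sets, so that the itinerary is a continuous map on $\A_0$. It intertwines $U_T$
with the shift on $\{0,1\}^\ZZ$, and it is onto by A). Hence $\A=\bigcup_{0\le t\le T}U_t\A_0$
satisfies (1).

Suppose that $x(t)$ is asymptotic to an almost periodic function $\tilde x$. The sequence
$k\mapsto\tilde x(kT+\cdot)\in C([0,T])$ is almost periodic, so it has integer almost periods
$p\ge1$ with arbitrarily small error. For such a $p$, $\alpha_{k+p}=\alpha_k$ for all large $k$.
This proves (2).

The measure in (3) is given by the variational principle. We choose $t>0$ such that $U_t$ is
ergodic. The functions $\psi\mapsto\psi_n$ generate the Borel $\sigma$-algebra and the entropy is
positive. So, one of them is not measurable with respect to the Pinsker algebra of $U_t$. By the
Rokhlin--Sinai theorem \cite{RS}, the spectrum of $U_t$ is absolutely continuous on the orthogonal
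complement of the Pinsker factor. Therefore, the spectral measure of this function is not singular
for $U_t$, and hence it is not singular for the flow. \qed

\appendix

\section{Appendix: Localization estimates}

This appendix contains the verification of {\bf H1}. The first part of the argument is the
fractional moment method of \cite{AM,Aizenman}, which is very short on a half-line. We include it
because we need the rate of decay.

\begin{lemma}\label{lemloc}
Assume {\bf R1}--{\bf R2} and let $\ep$ be small. Almost surely, the Jacobi matrix $H$ on
$\{1,2,\dots\}$ is $K_0$-localized and satisfies $a_n\le K_0\,\ep^{0.9n}$, for some finite random
$K_0$.
\end{lemma}

\begin{proof}
We first restrict $H$ to $[1,N]$. Let $g_i(E)$ be the diagonal Green function at $i$ of the
restriction to $[i,N]$, so that $g_i=(V_i-E-J_i^2g_{i+1})^{-1}$. For $0<s<1$, the average of
$|g_i|^s$ over $V_i$ is bounded by a constant $C_s$. Outside a finite set of energies, an
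eigenfunction with energy $E$ satisfies
\[
|\phi(n)/\phi(1)|=\prod_{i=2}^nJ_{i-1}|g_i(E)| .
\]
The right-hand side does not depend on $V_1$. We have $\partial E_j/\partial V_1=\phi_j(1)^2$, and
each $E$ is an eigenvalue for at most one value of $V_1$. Changing variables from $V_1$ to $E$, and
then averaging over $V_2,\dots,V_n$ in this order, we get
\[
\EE\sum_j|\phi_j(1)|^{2-s}|\phi_j(n)|^s\le C\,(C_s\ep^s)^{n-1}.
\]
Since $\sum_j\phi_j(n)^2=1$, H\"older's inequality bounds $Q_n=\sum_j|\phi_j(1)\phi_j(n)|$ by the
power $1/(2-s)$ of the last sum. Taking $s=0.99$ and $\ep$ small, we obtain
$\EE Q_n\le C(\ep)\,\ep^{0.96n}$.

We have $Q_n=\int|P_n|\,d\mu$, where $\mu$ is the spectral measure of the cyclic vector
$\mathbf e_1$. In this form the estimate passes to the limit $N\to\infty$. Hence, almost surely,
$Q_n\le K\ep^{0.95n}$ for some finite $K$. In particular, $P(E)$ is summable for $\mu$-almost every
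$E$, and $H$ has a basis of eigenfunctions.

We order the eigenfunctions so that $|\phi_j(1)|$ decreases. At most $2R$ of them have half of
their mass in $[1,R]$. The others satisfy $\sum_{n>R}|\phi_j(n)|\ge1/\sqrt2$, and therefore
$|\phi_j(1)|\le\sqrt2\sum_{n>R}Q_n$. It follows that $|\phi_j(1)|\le CK\ep^{j/3}$. By H\"older's
inequality, if $256^{20}\ep^{1/3}<1$,
\[
a_n\le Q_n^{0.95}\Big(\sum_j256^{20j}|\phi_j(1)|\Big)^{0.05}\le K'\ep^{0.9n}.
\]
Finally, the law of large numbers gives $W_n\le K''(C/\ep)^n$, where $C$ depends only on
$\EE|\log\xi_1|$. Thus, $\sum W_na_n^3$ converges for $\ep$ small.
\end{proof}

\end{document}
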